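\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\ra}{\rightarrow}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}

\title[Gauss maps and canonical maps]{Gauss Maps and Canonical Maps of smooth Subvarieties of Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

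\begin{document}

\begin{abstract}
We prove an analogue for Abelian varieties of Zak's theorem on the birationality of the Gauss map. Let $X$ be a smooth subvariety of an Abelian variety $A$, of dimension and codimension at least $2$, which generates $A$, has trivial stabilizer and is not a product. Then its Gauss map is birationally the quotient by a cyclic group, of order at most $6$, and at most $2$ if $A$ is simple.

We then describe the canonical map of an arbitrary manifold of general type, of dimension $n\geq 2$, with globally generated cotangent bundle. Except for theta divisors and \'etale covers of products, it is birational onto its image or birationally such a cyclic quotient. Its degree is always at most $(n+1)!$, with equality exactly for theta divisors.
\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth irreducible subvariety $X$, of dimension $n$, of a complex Abelian variety $A=V/\Lambda$ of dimension $g$. Translating the tangent spaces to the origin gives the Gauss map
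$$\gamma : X \ra \Gr(n,V).$$
Its Pl\"ucker coordinates are holomorphic $n$-forms, so $\gamma$ is a linear projection of the canonical map $\Phi_X$. If $X$ is of general type, both maps are finite, by a theorem of Ran (\cite{ran}, see also \cite{debarre}). The question is then to find their degrees, by which we always mean the degrees onto their images.

There are two classical models for an answer. The canonical map of a curve of genus at least $2$ is birational unless the curve is hyperelliptic. The Gauss map of a smooth nonlinear subvariety of projective space is finite and birational, by Zak's theorem \cite{zak}.

For hypersurfaces in Abelian varieties, Catanese and Cesarano \cite{cc} proved that $\Phi_X$ is birational when the pair $(A,X)$ is general and the polarization is not principal. This extended a result of \cite{cs}, and a second proof is in \cite{catanese}. Both proofs specialize $X$ to a covering of a theta divisor. In higher codimension no such specialization is available, and we only know of results on particular varieties. One of them shows that there are unexpected exceptions: the surfaces found by Schoen \cite{schoen} in Abelian fourfolds have a canonical map of degree $2$ \cite{cmr}.

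Here we treat every codimension, with no generality assumption on $A$ or on $X$. To study $\gamma$ one may divide by the stabilizer $\{t\in A \mid X+t=X\}$. One may also assume that $X$ generates $A$, that is, lies in no translate of a proper Abelian subvariety. Let $u$ be the differential of the inclusion, seen as a $V$-valued $1$-form on $X$. Then $\gamma$ is invariant under the group
$$\mu_X := \{\sigma\in {\rm Aut}(X) \mid \sigma^*u=\zeta u \text{ for some } \zeta\in\CC^*\}.$$
For instance, if $X$ is symmetric, $X=a-X$, then $\mu_X$ contains the involution $x\mapsto a-x$. We call an Abelian variety \emph{special} if it is isogenous to a power of an elliptic curve with $j$-invariant $0$ or $1728$.

Our main theorem says that $\mu_X$ is the only obstruction.

\begin{thm}\label{main}
Let $X\subset A$ be a smooth subvariety of dimension $n\geq 2$ which generates $A$, has trivial stabilizer, and is not a product of two varieties of positive dimension.
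\begin{enumerate}
\item If $g\geq n+2$, the induced map $X/\mu_X\ra\gamma(X)$ is birational.
\item If $g=n+1$, the covering $X/\mu_X\ra\PP^n$ has primitive monodromy group.
\end{enumerate}
The group $\mu_X$ is cyclic of order $1,2,3,4$ or $6$. If $A$ is not special, it has order $2$ when $X$ is symmetric and is trivial otherwise.
\end{thm}

Products must be excluded, because the degree of $\gamma$ is multiplicative (Proposition \ref{products}). Smoothness is needed too: for the singular subvariety $W_n$ of a hyperelliptic Jacobian the degree is $2^n$. Part (1) implies a Torelli theorem, namely that $X$ is determined by its Gauss image (Corollary \ref{torelli}).

Part (2) may be compared with Debarre's theorem that the monodromy group is the full symmetric group for a \emph{general} theta divisor, which is a main tool of \cite{cc} (see Theorem 1.3 there, and also \cite[Conjecture 8]{kraemer}). Our conclusion is weaker, but it holds for every $X$.

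For the canonical map we do not need an embedding. It suffices that $\Omega^1_X$ be globally generated, which means that the Albanese map is unramified. We call $X$ \emph{indecomposable} if it has no finite \'etale map onto a product of two manifolds of positive dimension.

\begin{thm}\label{canonical}
Let $X$ be an indecomposable projective manifold of general type and of dimension $n\geq 2$, with $\Omega^1_X$ globally generated. Then one of the following holds.
\begin{enumerate}
\item $\Phi_X$ is birational onto its image.
\item $X$ is the theta divisor of a principally polarized Abelian variety.
\item $\Phi_X$ induces a birational map of $X/\langle\sigma\rangle$ onto its image, where $\sigma$ has order $k\in\{2,3,4,6\}$ and acts on each $H^0(X,\Omega^p_X)$ as $\zeta^p$, for a primitive $k$-th root of unity $\zeta$.
\end{enumerate}
In case (3) we have $k=2$ unless $\Alb(X)$ is special. If $k=2$, then $\sigma$ has exactly $2^n\sum_{p=0}^n h^{p,0}(X)$ fixed points.
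\end{thm}

Case (3) is the analogue of a hyperelliptic curve. For $n=1$ the last formula counts the Weierstrass points, and for a Schoen surface it gives the $4(1+4+5)=40$ nodes of the canonical image found in \cite{cmr}. For $g\geq 3$ the theorem also contains the main theorem of \cite{cc} (Remark \ref{hypersurfaces}).

The canonical degree, when $\Phi_X$ is generically finite, is known to be bounded for surfaces \cite{beauville} and for Gorenstein minimal threefolds \cite{hacon}. For our varieties we get the sharp bound in each dimension.

\begin{thm}\label{bound}
Let $X$ be a projective manifold of general type and of dimension $n\geq 2$, with $\Omega^1_X$ globally generated. Then
$$\deg\Phi_X\leq (n+1)!,$$
with equality if and only if $X$ is a theta divisor.
\end{thm}

The proofs rest on one observation. The tangent bundle of $X$ is pulled back from the Gauss image, so we can average conjugation by $d\gamma$ over the fibres of $\gamma$. The average has no poles along the branch divisor. It therefore yields holomorphic tensors on $X$, and these are parallel for the K\"ahler--Einstein metric.

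The order $6$ does occur in Theorem \ref{main}. We have no example with $k>2$ in Theorem \ref{canonical}, and we have not been able to rule one out.

\begin{conj}\label{conj}
In case (3) of Theorem \ref{canonical} one always has $k=2$.
\end{conj}

In the last section we prove this for $n\leq 3$.

\section{Proof of the main theorem \ref{main}}

The plan is the following.

Step 2.1 determines the holonomy of $X$, and formulates a statement about arbitrary factorizations $X\ra Y\ra \Gr(n,V)$ of the Gauss map.

Step 2.2 constructs the averaging operator and shows that it is invertible.

Step 2.3, the Key Step, shows that this operator has one of two explicit forms.

Step 2.4 shows that in the first case $X\ra Y$ is \'etale in codimension one, and Step 2.5 that in the second case $X$ has codimension one and $Y=\PP^n$.

Step 2.6 produces the cyclic group and concludes the proof.

\subsection{Reduction to the case of full unitary holonomy.}

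In this section $X$ is a connected projective manifold of general type, of dimension $n$, and $f:X\ra A=V/\Lambda$ is a morphism whose differential $u:=df$ is injective at every point. The Gauss map is $\gamma(x):=u(T_xX)$, and $K_X=\gamma^*\hol(1)$.

If the stabilizer of $f(X)$ is finite, then $\gamma$ is finite \cite[Proposition 3.1]{debarre}, and so $K_X$ is ample. In particular the subvarieties in Theorem \ref{main} are of general type. Conversely, in our situation the stabilizer is finite, since a vector tangent to it gives a vector field on $X$.

By the theorem of Aubin and Yau, $X$ thus has a unique K\"ahler--Einstein metric with Einstein constant $-1$. We use it through the Bochner principle \cite{kobayashi}:

\begin{thm}\label{bochner}
On a compact K\"ahler--Einstein manifold, every holomorphic section of $T_X^{\otimes a}\otimes(\Omega^1_X)^{\otimes a}$ is parallel.
\end{thm}

If the restricted holonomy group is $U(n)$, the value of such a section at a point $x$ is therefore invariant under $GL(T_xX)$. By Hartogs' theorem, the same applies to sections defined outside a subset of codimension at least $2$.

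The next lemma is a variant of well known splitting results (compare \cite{split}, \cite{frankel}).

\begin{lemma}\label{splitting}
There is a finite \'etale map $X\ra X_1\times\dots\times X_r$, where each $X_j$ has ample canonical bundle, globally generated cotangent bundle, and restricted holonomy group $U(\dim X_j)$.

If $f$ is an embedding and $f(X)$ has trivial stabilizer, this map is an isomorphism.
\end{lemma}

\begin{proof}
Let $\tX=\tX_1\times\dots\times\tX_r$ be the de Rham decomposition of the universal cover into irreducible K\"ahler manifolds. There is no flat factor. The group $\Gamma:=\pi_1(X)$ permutes the factors, and a subgroup $\Gamma'$ of finite index preserves each of them.

Let $u_j$ be the composition of $u$ with the projector onto the $j$-th summand of the tangent bundle. It is a holomorphic $1$-form on the compact K\"ahler manifold $\tX/\Gamma'$, so it is closed. As it vanishes on the other summands, it is pulled back from $\tX_j$. Since $u=\sum u_j$ is everywhere injective,
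\begin{equation}\label{transversal}
u_j(T_p\tX_j)\cap u_l(T_q\tX_l)=0\qquad\text{for all } j\neq l,\ p\in\tX_j,\ q\in\tX_l .
\end{equation}
The group $\Gamma$ preserves $u$, so by \eqref{transversal} it cannot carry one factor to another. Hence $\Gamma=\Gamma'$.

Let $G_j$ be the group of holomorphic isometries of $\tX_j$ which preserve $u_j$. It is closed in the isometry group, so it acts properly. It acts freely, because an element fixing a point has the identity as its differential there. Its orbits lie in the fibres of $p\mapsto u_j(T_p\tX_j)$, which are discrete since $\gamma$ is finite. So the action is free and properly discontinuous.

Let $\Gamma_j\subset G_j$ be the image of $\Gamma$, and put $X_j:=\tX_j/\Gamma_j$. Then $X\ra\prod X_j$ is a covering, finite because $X$ is compact. Each $X_j$ is a compact K\"ahler--Einstein manifold with ample canonical bundle, and the components of $u_j$ generate its cotangent bundle.

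By Berger's classification \cite[Chapter 10]{besse}, the holonomy group of $\tX_j$ is the full unitary group unless $\tX_j$ is a bounded symmetric domain of rank at least $2$. In that case $b_1(X_j)=0$ by Matsushima's theorem \cite{matsushima}, which contradicts $u_j\neq0$.

For the last assertion, lift $f$ to $\tilde f=\sum f_j:\tX\ra V$, with $df_j=u_j$. For $\delta\in\Gamma_j$ we have $f_j\circ\delta=f_j+t$ with $t\in V$. Translation by $t$ preserves $\tilde f(\tX)$, so $t\in\Lambda$ if the stabilizer is trivial. Then $f$ factors through $\prod X_j$, and the covering has degree one if $f$ is injective.
\end{proof}

The K\"ahler--Einstein metric of a product is the product metric. Hence $X$ is indecomposable if and only if its restricted holonomy group is $U(n)$. By the lemma, this is the case in Theorem \ref{main}.

Steps 2.2 to 2.5 prove the following statement.

\begin{thm}\label{factor}
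Assume that $X$ is indecomposable, that $n\geq2$, and that $f(X)$ generates $A$. Let $\gamma=\psi\circ\pi$, where $\pi:X\ra Y$ is a finite morphism onto a normal variety and $\psi:Y\ra\Gr(n,V)$ is a morphism. Then either
\begin{enumerate}
\item[(a)] $\pi$ is \'etale in codimension one, or
\item[(b)] $g=n+1$ and $\psi:Y\ra\PP^n$ is an isomorphism.
\end{enumerate}
\end{thm}

\subsection{Averaging over the fibres of $\pi$.}

Let $m$ be the degree of $\pi$, let $Y^0$ be the smooth locus of $Y$, and put $X^0:=\pi^{-1}(Y^0)$. The complement of $X^0$ has codimension at least $2$.

Let $E\subset V\otimes\hol_Y$ be the pull-back by $\psi$ of the tautological subbundle, and let $N$ be the quotient bundle. The form $u$ identifies $T_X$ with $\pi^*E$. Let $F$ be the tangent bundle of $Y^0$. The differential $d\psi:F\ra\Hom(E,N)$ is given by
$$d\psi(v)(e)=\partial_v e \pmod E .$$
For $y\in Y^0$ and $\xi\in N_y^*$, put $\beta_\xi:=\xi\circ d\psi:F_y\ra E_y^*$, and define
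$$P_y:=\{h\in\Hom(E_y,F_y)\mid \beta_\xi h:E_y\ra E_y^* \text{ is symmetric for all }\xi\in N_y^*\}.$$

If $y$ has $m$ distinct preimages $x_1,\dots,x_m$, we have isomorphisms
$$\rho_i:=d\pi_{x_i}:E_y\ra F_y,\qquad i=1,\dots,m.$$
The bilinear form $\beta_\xi\rho_i$ is the Hessian at $x_i$ of the locally defined function $\xi\circ f$. Hence $\rho_i\in P_y$.

\begin{lemma}\label{hessian}
For general $y$ there is $\xi\in N_y^*$ such that $\beta_\xi$ is invertible. In particular $\dim P_y\leq n(n+1)/2$.
\end{lemma}

\begin{proof}
Every holomorphic $1$-form on a projective manifold of general type has a zero \cite{ps}. So the projection to $V^*$ of the total space of the conormal bundle,
$$\{(x,\xi)\in X\times V^*\mid \xi\circ u_x=0\},$$
is surjective. Source and target have dimension $g$, so this map is \'etale at a general point $(x,\xi)$. This means that the Hessian of $\xi\circ f$ at $x$ is nondegenerate.
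\end{proof}

The inverses $\rho_i^{-1}$ have poles along the ramification divisor, but these cancel in the average.

\begin{lemma}\label{trace}
The tensor $\kappa:=\frac1m\sum_i\rho_i\otimes\rho_i^{-1}$ extends to a holomorphic section of $\Hom(E,F)\otimes\Hom(F,E)$ on $Y^0$.
\end{lemma}

\begin{proof}
On a small open set $U\subset Y^0$ choose coordinates $y_b$ and a frame $e_a$ of $E$. On $\pi^{-1}(U)$ write $u=\sum_a\eta_ae_a$. The $\eta_a$ form a holomorphic coframe, so $\pi^*dy_b=\sum_c r_{bc}\eta_c$ with $r_{bc}$ holomorphic.

The matrix of $\rho_i$ is $(r_{bc}(x_i))$. The rows of $\rho_i^{-1}$ are the forms $\eta_a$, carried to $U$ by the $i$-th local inverse of $\pi$. So the components of $m\kappa$ are the coefficients of the traces ${\rm Tr}_\pi(r_{bc}\eta_a)$.

It is classical that the trace of a holomorphic $1$-form is holomorphic. Indeed, over a general point of the branch divisor $\pi$ has the local form $(s,z)\mapsto(t,z)=(s^e,z)$. The trace of $s^{j-1}ds$, for $j\geq1$, is $t^{j/e-1}dt$ if $e$ divides $j$, and is zero otherwise. Hartogs' theorem takes care of the remaining points.
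\end{proof}

Contracting $\kappa$ in three ways, we obtain holomorphic bundle maps on $Y^0$:
\begin{align*}
M&:\End(E)\ra\End(F), & M(a)&=\tfrac1m\textstyle\sum_i\rho_i\,a\,\rho_i^{-1},\\
M'&:\End(F)\ra\End(E), & M'(b)&=\tfrac1m\textstyle\sum_i\rho_i^{-1}\,b\,\rho_i,\\
\widehat M&:\Hom(E,F)\ra\Hom(E,F), & \widehat M(h)&=\tfrac1m\textstyle\sum_i\tr(\rho_i^{-1}h)\,\rho_i.
\end{align*}
Both $M$ and $M'$ preserve the identity and the trace, so they respect the subbundles $\End_0$ of traceless endomorphisms. Since $\rho_i\in P_y$, we have
\begin{equation}\label{image}
{\rm Im}(\widehat M_y)\subset P_y
\end{equation}
for general $y$, and by continuity for all $y\in Y^0$.

\begin{lemma}\label{invertible}
$M$ is an isomorphism at every point of $Y^0$.
\end{lemma}

\begin{proof}
The pull-back of $M'M$ gives a holomorphic endomorphism of $\End_0(T_X)$ on $X^0$. By Theorem \ref{bochner} and Schur's lemma it is multiplication by a constant $\lambda$. We must show that $\lambda\neq0$, and this can be checked at a general point $y$.

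Choose $\xi$ as in Lemma \ref{hessian}. Then the $Q_i:=\beta_\xi\rho_i$ are nondegenerate symmetric forms on $E_y$, and $Q_i^{-1}Q_j=\rho_i^{-1}\rho_j$. Let $\tau_i(a):=Q_i^{-1}a^tQ_i$ be the adjoint with respect to $Q_i$. We have
$$\tau_i\tau_j(a)=Q_i^{-1}Q_j\,a\,Q_j^{-1}Q_i=\rho_i^{-1}\rho_j\,a\,\rho_j^{-1}\rho_i .$$
Hence $M'M=\tau^2$, where $\tau:=\frac1m\sum_i\tau_i$.

Each $\tau_i$ has trace $\binom{n+1}{2}-\binom n2=n$ on $\End(E_y)$, and therefore trace $n-1$ on $\End_0(E_y)$. The same is true of $\tau$. As $n\geq2$, the operator $\tau$ is not nilpotent on $\End_0(E_y)$, and so $\lambda\neq0$.
\end{proof}

\subsection{The Key Step: there are only two possibilities for $M$.}

\begin{prop}\label{key}
One of the following holds on $Y^0$.
\begin{enumerate}
\item[(A)] There is a line subbundle $\sL\subset\Hom(E,F)$ such that, for each $y$, the nonzero elements of $\sL_y$ are isomorphisms and lie in $P_y$.
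\item[(B)] Locally $d\psi=\eta\otimes\nu$, where $\eta:F\ra E^*$ is an isomorphism and $\nu$ is a holomorphic section of $N$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{invertible} we can define a second product on $\End(E)$ by
$$a*b:=M^{-1}\big(M(a)M(b)\big).$$
Its pull-back is a holomorphic section of $T_X^{\otimes3}\otimes(\Omega^1_X)^{\otimes 3}$ on $X^0$. By Theorem \ref{bochner}, the product $*$ is invariant under $GL(E_y)$ for each $y$.

Fix a general point $y$, and omit it from the notation. Through $M$, the group $PGL(E)$ acts faithfully on $\End(F)$ by algebra automorphisms. This gives an injective homomorphism $PGL(E)\ra PGL(F)$, which is an isomorphism by dimension. Every automorphism of $PGL_n$ is inner, or inner composed with the contragredient. Hence $M$ has the same equivariance as one of the maps
\begin{align*}
{\rm (I)}\quad J(a)&=\omega\,a\,\omega^{-1}, &&\omega:E\xrightarrow{\ \sim\ }F,\\
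{\rm (II)}\quad J(a)&=\omega\,a^t\,\omega^{-1}, &&\omega:E^*\xrightarrow{\ \sim\ }F.
\end{align*}
Schur's lemma, applied to $J^{-1}M$, gives
\begin{equation}\label{shape}
M(a)=c\,J(a)+c'\tr(a)\,{\rm id}_F,\qquad c\neq0,\quad c+nc'=1.
\end{equation}
If $n=2$, then $\tr(a)\,{\rm id}-a=\epsilon^{-1}a^t\epsilon$ for any nonzero alternating form $\epsilon:E\ra E^*$. So for $n=2$ we may always write \eqref{shape} with $J$ of type (II).

The operator $M$ determines $\kappa$, and hence $\widehat M$. In terms of elementary matrices we have $\tr(a)\,{\rm id}=\sum_{j,l}e_{jl}\,a\,e_{lj}$ and $a^t=\sum_{j,l}e_{jl}\,a\,e_{jl}$. It follows that
\begin{align*}
{\rm (I)}\quad &\widehat M(h)=c\tr(\omega^{-1}h)\,\omega+c'h &&\text{for } h:E\ra F,\\
{\rm (II)}\quad &\widehat M(\omega q)=\omega\,(c\,q^t+c'q) &&\text{for } q:E\ra E^*.
\end{align*}
On the other hand $\widehat M$ has rank at most $n(n+1)/2$, by \eqref{image} and Lemma \ref{hessian}.

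\smallskip
\emph{Type (I), with $n\geq3$.} If $c'\neq0$, the rank is at least $n^2-1>n(n+1)/2$. Hence $c'=0$ and $M=J$ is multiplicative.

\smallskip
\emph{Type (II).} Here $\widehat M$ multiplies $\omega q$ by $c'+c$ if $q$ is symmetric, and by $c'-c$ if $q$ is alternating. It is not invertible, so $c'=\pm c$. Put $b_\xi:=\beta_\xi\omega\in\End(E^*)$.

Suppose $c'=-c$. If $n=2$, then $M(a)=\omega(\tr(a)\,{\rm id}-a^t)\omega^{-1}$ is multiplicative. If $n\geq3$, then \eqref{image} shows that $b_\xi q$ is symmetric for every alternating $q$, that is,
$$b_\xi\ell\wedge\ell'+\ell\wedge b_\xi\ell'=0\qquad\text{for all }\ell,\ell'\in E^*.$$
The representation of $\mathfrak{gl}_n$ on $\bigwedge^2\CC^n$ is faithful for $n\geq3$. So $b_\xi=0$ for all $\xi$, contradicting Lemma \ref{hessian}.

Suppose $c'=c$, so that $c=1/(n+1)$. Then $b_\xi q$ is symmetric for every symmetric $q$. Taking $q=\ell\otimes\ell$, we see that each nonzero $\ell\in E^*$ is an eigenvector of $b_\xi$. So $b_\xi$ is a scalar.

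\smallskip
We have shown that, at a general point, either $M$ is multiplicative, or
\begin{equation}\label{second}
J_0(a):=(n+1)M(a)-\tr(a)\,{\rm id}=\omega\,a^t\omega^{-1},\quad\text{and}\quad \beta_\xi\in\CC\,\omega^{-1}\ \text{ for all }\xi.
\end{equation}

The locus where $M$ is multiplicative is a closed analytic subset of $Y^0$. Suppose it is all of $Y^0$. Then at each point $M$ is conjugation by an isomorphism $\omega$, and $\widehat M$ has rank one, with image $\CC\,\omega$. By \eqref{image}, the line bundle $\sL:={\rm Im}(\widehat M)$ satisfies (A).

Otherwise \eqref{second} holds on a dense subset. By continuity $J_0$ is then a unital anti-homomorphism, hence an anti-isomorphism, at every point of $Y^0$. The maps $\eta:F\ra E^*$ with $\eta J_0(a)=a^t\eta$ for all $a$ thus form a line subbundle of $\Hom(F,E^*)$, whose nonzero elements are invertible. Again by continuity, all the $\beta_\xi$ lie in it. This is (B).
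\end{proof}

\subsection{In case (A) the map $\pi$ is \'etale in codimension one.}

We construct a holomorphic connection on $\sL$. Let $\omega$ be a local generator of $\sL$. Its inverse
$$\theta:=\omega^{-1}:F\ra E\subset V\otimes\hol_{Y^0}$$
is a local generator of $\sL^{-1}$, and it is also a $V$-valued $1$-form. For vector fields $v,w$ we have
$$d\theta(v,w)\equiv d\psi(v)(\theta w)-d\psi(w)(\theta v)\equiv 0\pmod E,$$
because $\omega$ lies in $P_y$ at each point. So $d\theta$ takes values in $E$, and we may define a holomorphic $1$-form by
$$\alpha_\theta(v):=\frac1{n-1}\tr\big(w\mapsto\omega(d\theta(v,w))\big).$$
If $\theta$ is replaced by $h\theta$, with $h$ an invertible function, then $\omega(d\theta(v,w))$ changes by $d\log h(v)\,w-d\log h(w)\,v$. Hence
$$\alpha_{h\theta}=\alpha_\theta+d\log h .$$
So the $\alpha_\theta$ are the connection forms of a holomorphic connection on $\sL^{-1}$. In particular $\pi^*\sL$ has degree zero on every smooth complete curve in $X^0$.

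Let $R$ be the ramification divisor of $\pi$. Since $F\cong E\otimes\sL$, on $X^0$ we have
$$\hol(R)\cong\pi^*(\det F\otimes\det E^{-1})\cong\pi^*\sL^{\otimes n}.$$
A general complete intersection curve $C$ of very ample divisors lies in $X^0$. Therefore $R\cdot C=0$, which forces $R=0$. This is conclusion (a).

\subsection{In case (B) the codimension is one and $Y=\PP^n$.}

The first assertion is a classical local computation (compare \cite{gh}). Near a general point of $X$, lift $f$ to $V$, and denote partial derivatives by subscripts. By (B) we have $f_{ij}\equiv Q_{ij}\nu$ modulo $\pi^*E$, where $\nu\neq0$ and the matrix $Q$ is invertible. Let $W$ be the subbundle of $V\otimes\hol$, of rank $n+1$, spanned by $\pi^*E$ and $\nu$.

Let $\xi$ be a local section of $W^\perp$. Differentiating $\xi(f_i)=\xi(f_{ij})=0$ gives $\xi_l(f_i)=0$ and
$$\xi_l(\nu)\,Q_{ij}=\xi_l(f_{ij})=-\xi(f_{ijl})=\xi_j(\nu)\,Q_{il}.$$
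As $n\geq2$ and the columns of $Q$ are independent, $\xi_l(\nu)=0$ for all $l$. So $W^\perp$ is stable under differentiation, and is therefore a constant subspace of $V^*$. It annihilates $u$, and $f(X)$ generates $A$. Hence $W^\perp=0$ and $g=n+1$.

Now $\psi:Y\ra\PP^n$ is finite, and by (B) its differential at a point of $Y^0$ is either invertible or zero. It cannot vanish along a divisor, since that divisor has positive dimension and would be contracted. So $\psi$ is \'etale in codimension one. By purity of the branch locus it is \'etale, and hence it is an isomorphism.

This is conclusion (b), and Theorem \ref{factor} is proven. \qed

\subsection{The cyclic group appears, and the proof is completed.}

\begin{lemma}\label{cyclic}
In case (a) of Theorem \ref{factor}, the map $\pi$ factors as
$$X\ra X'\ra X'/\langle\sigma\rangle=Y.$$
Here $X\ra X'$ is \'etale, $u$ descends to $X'$, and $\sigma^*u=\zeta u$, where $\sigma$ and $\zeta$ have the same order $k\in\{1,2,3,4,6\}$. If $k>2$, then $A$ is special.

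If $f$ is an embedding and $f(X)$ has trivial stabilizer, then $X'=X$.
\end{lemma}

\begin{proof}
Let $Z\ra Y$ be a normal Galois covering which is \'etale in codimension one and dominates $X$, for instance the Galois closure of $\pi$. Let $G$ be its group, and write $X=Z/H$. By purity $Z\ra X$ is \'etale, so $Z$ is smooth with restricted holonomy group $U(n)$. Let $f_Z$ and $u_Z$ be the pull-backs of $f$ and $u$.

For $s\in G$, the forms $u_Z$ and $s^*u_Z$ have the same image at each point. So they differ by an automorphism of $T_Z$, which is a constant by Theorem \ref{bochner}. We obtain a character $\lambda:G\ra\CC^*$ with $s^*u_Z=\lambda(s)u_Z$.

Its kernel $G_0$ contains $H$. It acts freely, since an element of $G_0$ has finite order and has the identity as its differential at any fixed point. Take $X':=Z/G_0$, and let $\sigma$ generate the cyclic group $G/G_0$.

The periods of $u_Z$ form a sublattice $\Lambda'\subset\Lambda$ of finite index, which is stable under $\zeta:=\lambda(\sigma)$. The real scalar $\zeta+\zeta^{-1}$ preserves $\Lambda'$, so it is an integer, and $k\in\{1,2,3,4,6\}$. If $k>2$, then $\Lambda'$ is a free $\ZZ[\zeta]$-module, and $V/\Lambda'\cong(\CC/\ZZ[\zeta])^g$.

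Finally, for $s\in G_0$ we have $f_Z\circ s=f_Z+t$, with $t$ in the stabilizer of $f(X)$. Under the last assumptions $t=0$ and $s\in H$. Hence $G_0=H$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
The group $\mu_X$ is finite, as $X$ is of general type. It embeds in $\CC^*$ by $\sigma\mapsto\zeta$, because the stabilizer is trivial. Its image contains $-1$ exactly when $X$ is symmetric. The argument with periods just given proves the other assertions on its order.

By Lemma \ref{splitting}, $X$ is indecomposable. Let $Y$ be the normalization of $\gamma(X)$ in any field between $\CC(\gamma(X))$ and $\CC(X/\mu_X)$, and apply Theorem \ref{factor}. In case (a), Lemma \ref{cyclic} shows that $Y$ is the quotient of $X$ by a subgroup of $\mu_X$, and so $Y=X/\mu_X$.

If $g\geq n+2$ this is the only case, which proves (1). If $g=n+1$ the only other possibility is $Y=\PP^n$. So there is no proper intermediate field, which is (2).
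\end{proof}

The same arguments give two complements.

\begin{cor}\label{torelli}
Let $X\subset V/\Lambda$ and $X^\sharp\subset V/\Lambda^\sharp$ be as in Theorem \ref{main} (1), with the same Gauss image. Then there is an isomorphism $X\cong X^\sharp$ under which the forms $u$ and $u^\sharp$ agree up to a constant factor.
\end{cor}

\begin{proof}
Both varieties are \'etale in codimension one over the normalization $Y$ of the Gauss image. In the proof of Lemma \ref{cyclic}, choose $Z$ dominating both. By Theorem \ref{bochner}, the forms $u_Z$ and $u^\sharp_Z$ differ by a constant factor. So they define the same character of $G$, and $X=Z/G_0=X^\sharp$.
\end{proof}

\begin{prop}\label{products}
Let $X\subset A$ be smooth with trivial stabilizer, write $X=X_1\times\dots\times X_r$ as in Lemma \ref{splitting}, and let $\gamma_j$ be the Gauss map of $(X_j,u_j)$. Then $\deg\gamma=\prod_j\deg\gamma_j$.
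\end{prop}

\begin{proof}
Let $Y$ be the normalization of $\gamma(X)$, and let $x_1,\dots,x_m$ be the points over a general $y\in Y$. The projector $p_j$ of $T_X$ onto its $j$-th summand gives elements $p_j(x_i)\in\End(E_y)$.

The coefficients of the polynomial $\prod_i(t-p_j(x_i))$ extend to holomorphic sections of the symmetric powers of $\End(E)$. Their pull-backs to $X$ are parallel. So the restricted holonomy group $\prod_l U(\dim X_l)$ at $x_1$ permutes the $p_j(x_i)$, and, being connected, it fixes them.

Each $p_j(x_i)$ is therefore a sum of some of the projectors $p_l(x_1)$. By \eqref{transversal} only $l=j$ can occur. Thus all the $x_i$ lie in one fibre of $\gamma_1\times\dots\times\gamma_r$. Conversely, $\gamma$ is constant on such a fibre.
\end{proof}

\section{Canonical maps}

In this section $X$ is a projective manifold of general type with $\Omega^1_X$ globally generated, and $f:X\ra A$ is its Albanese map. We need two lemmas, one for each case of Theorem \ref{factor}.

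\begin{lemma}\label{etale}
Let $\epsilon:X\ra X'$ be finite and \'etale, with $\Omega^1_{X'}$ globally generated. If all ratios of canonical forms on $X$ lie in $\CC(X')$, then $\epsilon$ is an isomorphism.
\end{lemma}

\begin{proof}
Since $p_g(X')>0$, every canonical form on $X$ is the pull-back of a rational form on $X'$, which is necessarily regular. Writing $\epsilon_*K_X=K_{X'}\oplus\sG$, we get $H^0(\sG)=0$.

The map $X\ra\Alb(X')$ is finite. By generic vanishing (\cite{gl}, \cite[\S1]{el}), $H^i(K_X\otimes\epsilon^*\alpha)=0$ for $i>0$ and general $\alpha\in\Pic^0(X')$. By semicontinuity,
$$0=h^0(\sG)\geq h^0(\sG\otimes\alpha)=\chi(\sG)=(\deg\epsilon-1)\,\chi(K_{X'}).$$
A variety of maximal Albanese dimension has $\chi(K)>0$ unless its Albanese image is fibred by tori \cite[Theorem 3]{el}. The Albanese image of $X'$ has finite stabilizer, as we saw in Step 2.1. Hence $\chi(K_{X'})>0$ and $\deg\epsilon=1$.
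\end{proof}

\begin{lemma}\label{theta}
If $n\geq2$ and $q(X)=p_g(X)=n+1$, then $f$ embeds $X$ as a theta divisor.
\end{lemma}

\begin{proof}
The normal bundle of $f$ is $K_X$, so we have exact sequences
$$0\ra\Omega_X^{p-1}\otimes K_X^{-1}\ra{\textstyle\bigwedge^p}V^*\otimes\hol_X\ra\Omega_X^p\ra0 .$$
By Akizuki--Nakano vanishing, $H^0(\Omega^p_X\otimes\alpha)=\bigwedge^pV^*\otimes H^0(\alpha)$ for $p<n$ and all $\alpha\in\Pic^0(X)$.

By Serre duality and Hodge symmetry, $h^i(K_X\otimes\alpha)=h^0(\Omega_X^{n-i}\otimes\alpha)$. So this number vanishes for $i>0$ and $\alpha\neq0$. Moreover
$$\chi(K_X)=\sum_{p=0}^n(-1)^{n-p}\binom{n+1}{p}=1 .$$

We now use the following characterization \cite[Proposition 3.1]{blnp}. Suppose that $\chi(K_X)=1$, that $q(X)>n$, and that the sets $\{\alpha\mid H^i(K_X\otimes\alpha)\neq0\}$ are finite for all $i>0$. Then the Albanese map is birational onto a theta divisor.

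An irreducible theta divisor is normal \cite[Theorem 1]{el}, and $f$ is finite. So $f$ is an embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canonical}]
The Pl\"ucker coordinates of $\gamma$ are canonical forms without common zeros. So $\Phi_X$ is a finite morphism, and $\gamma$ factors through the normalization $Y$ of its image. We apply Theorem \ref{factor}.

In case (b), each canonical form is the pull-back by $\gamma$ of a rational section of $\hol_{\PP^n}(1)$, which is necessarily regular. So $p_g(X)=n+1$, and Lemma \ref{theta} gives (2).

In case (a), Lemmas \ref{cyclic} and \ref{etale} give $Y=X/\langle\sigma\rangle$, where $\sigma$ acts on $H^0(\Omega^1_X)$ as $\zeta$. They also give the assertions on $k$. If $k=1$ we are in case (1), so assume $k>1$.

Since $\Phi_X\circ\sigma=\Phi_X$, the action of $\sigma$ on $H^0(K_X)$ is scalar. Looking at products of $1$-forms, we see that the scalar is $\zeta^n$. A nonzero holomorphic $p$-form has a nonzero product with $n-p$ suitable $1$-forms. Applying this to eigenvectors, we find that $\sigma$ acts on $H^0(\Omega^p_X)$ as $\zeta^p$. This is (3).

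At a fixed point the differential of $\sigma$ is $\zeta\cdot{\rm id}$. So the fixed points are isolated, and the holomorphic Lefschetz formula reads
\begin{equation}\label{lefschetz}
\sum_{p=0}^n(-\bar\zeta)^p\,h^{p,0}(X)=\frac{|{\rm Fix}(\sigma)|}{(1-\zeta)^n}.
\end{equation}
For $\zeta=-1$ this gives the stated number of fixed points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
The canonical map of a smooth theta divisor is its Gauss map, which has degree $(n+1)!$. For any other indecomposable $X$ with $n\geq2$ the degree is at most $6$, and at most $2$ if $n=2$ by Lemma \ref{low} below. So it is smaller than $(n+1)!$. For a curve the degree is at most $2$.

In general let $X\ra X_0:=X_1\times\dots\times X_r$ be as in Lemma \ref{splitting}, and let $\Sigma$ and $\Sigma_0$ be the canonical images of $X$ and $X_0$. We have $\CC(\Sigma_0)\subset\CC(\Sigma)$. The compositum of $\CC(\Sigma)$ and $\CC(X_0)$ is the function field of an intermediate \'etale cover of $X_0$, so it equals $\CC(X)$ by Lemma \ref{etale}. Therefore
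$$\deg\Phi_X\leq\deg\Phi_{X_0}=\prod_j\deg\Phi_{X_j}\leq\prod_j(\dim X_j+1)! .$$
For $r\geq2$ the last number is strictly smaller than $(n+1)!$.
\end{proof}

\begin{rem}\label{hypersurfaces}
We indicate how the main theorem of \cite{cc} follows when $g\geq3$. Let $L$ be ample on $A$ with $h^0(L)>1$, and let $X\in|L|$ be smooth. By Lefschetz' theorem $A=\Alb(X)$. Hence $X$ is indecomposable, because in Lemma \ref{splitting} we have $q(X)\geq\sum_j(\dim X_j+1)=n+r$.

If $\Phi_X$ is not birational we are in case (3), and $\sigma$ extends to an affine automorphism of $A$ preserving $L$. In the exact sequence
$$0\ra H^0(K_A)\ra H^0(K_A(X))\ra H^0(K_X)$$
it acts on the outer terms by the distinct scalars $\zeta^{n+1}$ and $\zeta^n$. So $X$ is an isolated fixed point of $\sigma$ in $|L|$. Only finitely many affine automorphisms preserve $L$. Thus, for every $A$, all but finitely many smooth members of $|L|$ have a birational canonical map.
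\end{rem}

\section{Remarks on the conjecture}

By Theorem \ref{canonical}, Conjecture \ref{conj} only concerns manifolds whose Albanese variety is special.

The Gauss map alone cannot decide it. Let $\zeta$ have order $6$ and let $A=(\CC/\ZZ[\zeta])^g$. Let $X\subset A$ be the preimage of a general complete intersection of very ample divisors on $A/\langle\zeta\rangle$, of dimension and codimension at least $2$. Then $X$ is smooth, and $A=\Alb(X)$.

This $X$ is indecomposable. Otherwise its normal bundle, which is ample, would be a direct sum of pull-backs from the factors $X_j$. After dividing by the stabilizer, if there is one, we obtain a subvariety as in Theorem \ref{main} whose Gauss map has degree $6$.

For the canonical map there is a further restriction, coming from \eqref{lefschetz}.

\begin{lemma}\label{low}
Conjecture \ref{conj} holds for $n\leq3$.
\end{lemma}

\begin{proof}
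Suppose $k>2$. Replacing $\sigma$ by a power, we may assume that $-\zeta=e^{i\vartheta}$ with $\vartheta=\pi/3$ or $\pi/2$. Multiply \eqref{lefschetz} by $e^{in\vartheta/2}$. The right hand side becomes real, and therefore
\begin{equation}\label{sines}
\sum_{p<n/2}\big(h^{n-p,0}-h^{p,0}\big)\,\sin\big((n/2-p)\,\vartheta\big)=0 .
\end{equation}
For $n\leq3$ all the sines are positive, and $h^{n,0}>1=h^{0,0}$. This is a contradiction for $n=2$.

For $n=3$ it remains to see that $h^{2,0}\geq h^{1,0}$. The number $h^{2,0}$ is at least the dimension of the span in $\bigwedge^2V$ of the spaces $\bigwedge^2\gamma(x)$. The spaces $\gamma(x)$ span $V$, and we add them one at a time. If one of them raises the dimension of the span in $V$ by $j\leq 3$, it raises the dimension of the span in $\bigwedge^2V$ by at least $3-\binom{3-j}{2}\geq j$.
\end{proof}

For large $n$ the sines in \eqref{sines} change sign, and this argument fails.

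It also remains to classify the manifolds with $k=2$. Among those with $q(X)\geq n+2$, the only ones we know are the Schoen surfaces.

\end{document}
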